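\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Rn}{\mathbb R^n}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\spt}{spt}

\begin{document}
\title{Mattila's integral in high dimensions and exceptional rotations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Mattila's integral of two Frostman measures on $\Rn$ with exponents $s$ and $t$ converges whenever $s+t>n$, provided that $n$ is sufficiently large. As a first application, two Borel sets with $\dim A+\dim B>n$ determine a set of distances of positive measure. As a second, the intersection inequality $\dim A\cap(g(B)+z)\geq s+t-n$ holds for positively many $z$ outside a set of rotations $g$ of dimension at most $n(n-1)/2-(1-\kappa_n)(s+t-n)$, where $\kappa_n\to0$. Mattila conjectured this bound with $\kappa_n=0$. We show that his conjecture fails for every $n\geq2$.
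\end{abstract}
\maketitle

\section{Introduction}

For $0<s\leq n$ let $\F_s$ be the set of Borel measures $\mu$ on the unit ball of $\Rn$ such that $\mu(B(x,r))\leq r^s$ for all $x$ and $r>0$. Write $\|\mu\|$ for the total mass and
$$\sigma(\mu)(r)=\int_{S^{n-1}}|\widehat\mu(rv)|^2\,d\sigma^{n-1}v.$$
Mattila \cite{M1} showed that both distance sets and intersections under rigid motions are controlled by the integral
\begin{equation}\label{MI}
\int_0^\infty\sigma(\mu)(r)\,\sigma(\nu)(r)\,r^{n-1}\,dr.
\end{equation}
One would like it to be finite for $\mu\in\F_s$, $\nu\in\F_t$ as soon as $s+t>n$. We shall prove this in high dimensions. The notation is explained in Section \ref{prel}.

\begin{thm}\label{main}
For every $0<\kappa<1$ there is $n_0(\kappa)$ with the following property. If $n\geq n_0(\kappa)$ and $s+t>n$, then for all $\mu\in\F_s$, $\nu\in\F_t$ and $R\geq1$,
\begin{equation}\label{maineq}
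\int_R^{2R}\sigma(\mu)(r)\,\sigma(\nu)(r)\,r^{n-1}\,dr\leq C(n,s,t,\kappa)\,R^{-(1-\kappa)(s+t-n)}\|\mu\|\|\nu\|.
\end{equation}
In particular, \eqref{MI} is finite.
\end{thm}

Finiteness was known when $s+t>n$ and $s>(n+1)/2$, by \cite{M1}, and when $s+(n-1)t/n>n$, by the estimates of Wolff \cite{W} and Du and Zhang \cite{DZ}. For $s=t$ the second condition reads $s>n^2/(2n-1)>n/2+1/4$. Some restriction on $n$ is needed, since in the plane no such bound holds for $s=t<4/3$, see \cite{GIOW}.

The first application concerns $D(A,B)=\{|x-y|:x\in A,\ y\in B\}$.

\begin{thm}\label{dist}
Let $n\geq n_0(1/2)$. If $A,B\subset\Rn$ are Borel sets with $\dim A+\dim B>n$, then $\mathcal L^1(D(A,B))>0$.
\end{thm}

The case $A=B$ is Falconer's conjecture \cite{F}, recently proved for all $n\geq2$ in \cite{OAI}; see also \cite{ILL} and \cite{BIY}. To my knowledge those works give neither the convergence of \eqref{MI} nor Theorem \ref{dist} in its full range. We do not use them.

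The second application is to intersections.

\begin{thm}\label{inter}
Let $n\geq n_0(\kappa)$ and $s+t>n$. Let $A\subset\Rn$ be $\mathcal H^s$ measurable with $0<\mathcal H^s(A)<\infty$, and let $B\subset\Rn$ be $\mathcal H^t$ measurable with $0<\mathcal H^t(B)<\infty$. Then there is a Borel set $E\subset O(n)$ with
\begin{equation}\label{exc}
\dim E\leq n(n-1)/2-(1-\kappa)(s+t-n)
\end{equation}
such that for $g\in O(n)\setminus E$,
\begin{equation}\label{concl}
\mathcal L^n(\{z\in\Rn:\dim A\cap(g(B)+z)\geq s+t-n\})>0.
\end{equation}
\end{thm}

In \cite[Theorem 4.1]{M3} this was proved with $s+(n-1)t/n-n$ in place of $(1-\kappa)(s+t-n)$. That bound is empty near $s+t=n$. For recent progress in the plane on almost all rotations, see \cite{PST}.

It was conjectured in \cite{M3} that \eqref{exc} holds with $\kappa=0$ when $n\geq3$, and that $\dim E\leq\max\{3-s-t,0\}$ when $n=2$. Theorem \ref{inter} confirms this up to a factor tending to $1$. The conjecture itself is false.

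\begin{thm}\label{example}
Let $n\geq2$, $n/2<s<n$ and $t=n-1+s/n$. There are compact sets $A,B\subset\Rn$ with $\dim A=s$ and $\dim B=t$ such that
$$\dim\{g\in O(n):\mathcal L^n(A-g(B))=0\}\geq\frac{n(n-1)}2-(s+t-n)+\frac{2s-n}{n}.$$
\end{thm}

For $n=2$ the right hand side is $1-s/2>0$. Passing to subsets of positive and finite measure in slightly smaller dimensions, we get counterexamples for every $n\geq2$.

The proof of Theorem \ref{main} does not go through pointwise decay of $\sigma(\mu)$. As in G\"otze's work on lattice points \cite{Go}, we take the Fourier transform in the variable $r^2$. Then \eqref{MI} becomes an integral over time of the correlation between a measure and its Schr\"odinger evolution. In Section \ref{waves} we show that the total energy of a Schr\"odinger wave on sets of dimension about $n/2$, taken over many times, is hardly more than its initial energy. This alone just misses the $L^2$ bound we need. In Section \ref{integral} we use additive combinatorics to apply it forwards and backwards in time at once, which gives almost an $L^1$ bound.

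\section{Preliminaries}\label{prel}

Lebesgue measure is $\mathcal L^n$, Hausdorff measure is $\mathcal H^s$ and Hausdorff dimension is $\dim$. We write $|A|$ for cardinality or for length, and $\widehat\mu(\xi)=\int e^{-2\pi ix\cdot\xi}\,d\mu x$. For Frostman's lemma and other background, see \cite{M2}. The constants in $\lesssim$ may depend on $n$ and on other fixed parameters.

We need the following result of Mattila. It is \cite[Theorem 3.1]{M3} with $p=2$ for the maps $(x,y)\mapsto x-g(y)$, as applied in Section 4 of that paper.

\begin{thm}\label{slicing}
Let $s+t>n$ and let $\theta$ be a finite Borel measure on $O(n)$. Suppose that
\begin{equation}\label{L2}
\iint|\widehat\mu(\xi)|^2|\widehat\nu(g^{-1}\xi)|^2\,d\xi\,d\theta g\lesssim\|\mu\|\|\nu\|\quad\text{for all }\mu\in\F_s,\ \nu\in\F_t.
\end{equation}
If $A$ and $B$ are as in Theorem \ref{inter}, then \eqref{concl} holds for $\theta$ almost all $g$.
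\end{thm}

The Schr\"odinger group is $S_\tau f(x)=\int e^{2\pi i(x\cdot\xi-\tau|\xi|^2/2)}\widehat f(\xi)\,d\xi$. Its kernel is a constant of modulus $|\tau|^{-n/2}$ times $e^{\pi i|x-y|^2/\tau}$. Hence
\begin{equation}\label{disp}
\|S_\tau f\|_\infty\leq|\tau|^{-n/2}\|f\|_1,\qquad\|S_\tau f\|_4^4\leq|\tau|^{-n}\big\||f|*|f|\big\|_2^2.
\end{equation}
By Galilean invariance,
\begin{equation}\label{gal}
|S_{-\tau}(hS_\tau f)(x)|\leq\int|\widehat h(\xi)||f(x+\tau\xi)|\,d\xi.
\end{equation}

For finite $P\subset\Z^n$ let $\mathcal E(P)=\sum_z(1_P*1_P(z))^2$ be the additive energy. The next three facts are in \cite[Chapters 2 and 6]{TV}. Their constants do not depend on $n$.
\begin{itemize}
\item (Balog--Szemer\'edi--Gowers) If $\mathcal E(P)\geq|P|^3/K$ with $K\geq2$, there is $Y\subset P$ with $|Y|\geq K^{-C}|P|$ and $|Y+Y|\leq K^C|Y|$.
\item (Pl\"unnecke--Ruzsa) If $|Y+Y|\leq K|Y|$, then $|kY-lY|\leq K^{k+l}|Y|$.
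\item (Ruzsa covering) $X$ is covered by $|X+Y|/|Y|$ translates of $Y-Y$.
\end{itemize}
We also use Green's removal lemma \cite{Gr}. For every $\e>0$ there is $\delta>0$ such that, if $A_1,A_2,A_3\subset\Z\cap[-3L,3L]$ contain at most $\delta L^2$ solutions of $a_1+a_2=a_3$, then deleting at most $\e L$ elements from each set destroys all solutions.

Finally we fix some notation for information. Let $Q=2^M$ with $M$ large. In Section \ref{waves} all logarithms are to base $Q$. For discrete random variables, $\imath(X|Y)$ is the random variable $-\log\Pb(X=x\,|\,Y=y)$ evaluated at $(x,y)=(X,Y)$, and $\imath(X)$ is the unconditioned version. For real random variables we write
$$U\preceq V\ \text{ if }\ \E(U-V)^+\leq C/M,\qquad U\preceq_LV\ \text{ if }\ \E(U-V)^+\leq CL/M.$$
The second relation arises from adding $O(L)$ relations of the first kind. We say that $U\preceq V$ on an event if this holds with the expectation restricted to the event.

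If $g\geq0$ and $\E g\leq C$, then $\log g\preceq0$. In particular, if $X$ takes at most $CQ^a$ values for each value of $Y$, then $\imath(X|Y)\preceq a$. When this holds with $a=0$ we say that $Y$ \emph{almost determines} $X$. Since $\E[\Pb(X|Y')/\Pb(X|Y,Y')]\leq1$, the chain rule gives
\begin{equation}\label{mono}
\imath(X|Y)\preceq\imath(X|Y')\ \text{ and }\ \imath(Y')\preceq\imath(Y)\quad\text{if $Y$ almost determines $Y'$.}
\end{equation}

\section{Schr\"odinger waves on sparse sets}\label{waves}

Let $\phi(x)=(1+|x|)^{-n-1}$.

\begin{thm}\label{schr}
Let $\e>0$ and $R,\Lambda\geq1$. Let $T\subset[-R,R]$ be $1$-separated with $|T|\leq\Lambda$. For $\tau\in T$ let $Y_\tau\subset\Rn$ be a $1$-separated set such that
\begin{equation}\label{KT}
|Y_\tau\cap B(x,r)|\leq\Lambda\min\{r,R\}^{n/2}\quad\text{for }x\in\Rn,\ r\geq1.
\end{equation}
If $\spt\widehat f\subset B(0,6)$, then
$$\sum_{\tau\in T}\sum_{x\in Y_\tau}|S_\tau f|^2*\phi(x)\leq C(n,\e)R^\e\Lambda^{48/n}\|f\|_2^2.$$
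\end{thm}

The trivial bound has $\Lambda$ in place of $\Lambda^{48/n}$. The idea of the proof is as follows. At each point we choose a random frequency, one digit at a time, following the energy of the wave. A loss can occur only at scales where the time coordinate branches along the wave packets. If time branches at scale $Q^{2k}$ and frequency branches at scale $Q^{-i}$, the set is nearly translation invariant at scale $Q^{2k-i}$. Condition \eqref{KT} leaves room for only a few such $k$.

The local orthogonality scheme is that of the high-low method \cite{GMW}. The boxes below are similar to the phase space rectangles of \cite{CPZ}. That branching at matching scales forces saturation is a theme of Hochman's inverse theorem \cite{H}, and of \cite{OS} and \cite{CSWZ}. Here we prove the version we need directly.

\subsection*{Reductions and notation}
Splitting the spectrum into unit cubes and using Galilean invariance, which only translates each $Y_\tau$, we may assume that $\spt\widehat f\subset[0,1)^n$. Let $L$ be the least even integer with $Q^L>2R$. After a translation of time, $T\subset[0,Q^L)$. Put $Y=\{(x,\tau):\tau\in T,\ x\in Y_\tau\}$.

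The theorem is trivial if $\Lambda^{48/n}\geq R$, so we may assume $|Y|\leq R^C$. Sorting the points by the dyadic size of the summand, it is enough to bound $|Y|$ times the smallest summand. Define $\ell$ by
$$Q^\ell\|f\|_2^2=|Y|\min_{(x,\tau)\in Y}|S_\tau f|^2*\phi(x).$$
We shall show that, for a suitable $M$ and all large $L$,
\begin{equation}\label{goal}
\ell\leq(48/n)\log\Lambda+C(n)\e L.
\end{equation}
Implicit constants in this section never depend on $M$, $L$, $f$ or $Y$.

A cube of level $l$ is a $Q$-adic subcube of $[0,1)^n$ of side $Q^{-l}$. For such a cube $I$ let $u_I(x,\tau)=S_\tau f_I(x)$, where $\widehat{f_I}=1_I\widehat f$. Put
$$\phi_l(x)=Q^{-nl}\phi(Q^{-l}x),\qquad E_I(\cdot,\tau)=|u_I(\cdot,\tau)|^2*\phi_l.$$
We have $|u_I|^2\lesssim E_I$, and for $v\in I$,
\begin{equation}\label{const}
E_I(x',\tau')\lesssim E_I(x,\tau)\quad\text{if }|\tau'-\tau|\lesssim Q^{2l},\ |x'-x-(\tau'-\tau)v|\lesssim Q^l.
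\end{equation}
Indeed, $u_I(\cdot,\tau')$ is the convolution of $u_I(\cdot,\tau)$ with a bump function of width $Q^l$ centred at $(\tau'-\tau)v$. For any family of children $I'$ of $I$, local orthogonality gives
\begin{equation}\label{orth}
\Big|\sum u_{I'}(\cdot,\tau)\Big|^2*\phi_{l+1}\lesssim\sum E_{I'}(\cdot,\tau).
\end{equation}

Choose $y=(x,\tau)$ uniformly from $Y$. Starting from $I_0=[0,1)^n$, choose a child $I_{l+1}$ of $I_l$ with probability proportional to $E_{I_{l+1}}(y)$, for $0\leq l<L$. Let $v_l$ be the lower corner of $I_l$, and put $v_l=v=v_L$ for $l\geq L$. Define
$$G_l(y,v)=E_{I_l}(y)\Big/\sum_{I'\text{ child of }I_l}E_{I'}(y),$$
with $G_l=0$ if $f_{I_l}=0$. This makes sense for all $y\in\R^{n+1}$, and it depends on $v$ only through $v_l$. By construction,
\begin{equation}\label{flow}
\log E_{I_0}(y)=\log E_{I_L}(y)+\sum_{l<L}\log G_l+\imath(v|y).
\end{equation}

Put $\tau_k=\lfloor Q^{-2k}\tau\rfloor$ and
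$$[l,k,i]=\big(v_i,\ \tau_k,\ \lfloor Q^{-l}(x-\tau v_i)\rfloor\big),\qquad H(l,k,i)=\imath([l,k,i]).$$
Then $[l,k,i]$ almost determines $[l',k',i']$ if $l\leq l'$, $k\leq k'$, $i\geq i'$ and $2k\leq l'+i'$.

\subsection*{Branching}
Let $K$ be the random set of $k\geq1$ for which two values of $\tau_{k-1}$, differing by at least $2$, both have probability at least $Q^{-3}$ given $[k,k,k]$. We call such values \emph{popular}. Note that $K\subset[1,L/2]$.

A child of $I_l$ is \emph{popular} if its probability given $(y,v_l)$ is at least $Q^{-2n}$. Select popular children $I^0,\dots,I^{w}$ in turn, each with its corner as far as possible from the affine span of the previous corners. Stop when this distance is at most $C_0Q^{-l-1}$. Put $w(l)=w$, and let $W(l)$ be the span of the differences of the selected corners.

All popular children lie within $O(Q^{-l-1})$ of a translate of $W(l)$. By Gram--Schmidt, the matrix of differences has smallest singular value at least $c(n)C_0Q^{-l-1}$. Fix $C_0=C_0(n)$ large. Then for any points $p_j\in I^j$ the vectors $p_j-p_0$ have smallest singular value at least $Q^{-l-1}$, and they span a plane within $1/10$ of $W(l)$. Here the distance between planes is that between their orthogonal projections.

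Fix a finite $1/10$-net in the set of all linear subspaces of $\Rn$, and call its elements \emph{colours}. Let $\gamma(l)$ be a colour within $1/10$ of $W(l)$, so that $\dim\gamma(l)=w(l)$. A plane is \emph{close} to a colour if it is within $1/5$ of it.

Let $G(y,v)\geq0$ depend on $v$ only through some $v_i$ with $2k\leq l+i$. Let $G^*(y,v)$ be the supremum of $G(y',v)$ over the box
$$|\tau'-\tau|\leq Q^{2k},\qquad|x'-x-(\tau'-\tau)v|\leq Q^l.$$
For a colour $W$, let $\|G\|_{l,k,W}$ be the supremum, over all $y$, all $v$ and all planes $V$ close to $W$, of the average of $G^*((x+z,\tau),v)$ over the disc $\{z\in V:|z|\leq Q^{l+1}\}$. This increases with $k$. It changes only by a constant factor if the box is dilated by a constant or if $v$ is replaced by $v_i$. Also $\sup G\lesssim Q^n\|G\|_{l,k,W}$.

\begin{lm}\label{energy}
For every $l<L$ and every colour $W$,
$$\|G_l\|_{l,l,W}\lesssim Q^{n-\dim W},\qquad G_l\lesssim Q^{w(l)},\qquad\|G_l1_{\{\gamma(l)=W\}}\|_{l,l,W}\lesssim1.$$
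\end{lm}

\begin{proof}
Fix $I=I_l$ and one of the discs. By \eqref{const}, each $E_{I'}$ is comparable to a constant on the union $N$ of the boxes attached to the disc. By \eqref{const} and \eqref{orth}, the average of $G_l^*$ over a ball of radius $Q^{l+1}$ is $\lesssim1$. The $Q^l$-neighbourhood of the disc fills a proportion $\sim Q^{\dim W-n}$ of that ball. This gives the first bound.

Now fix $y_0\in N$, and write $u_I=u'+u''$, where $u'$ is the sum over the children which are popular at $y_0$. Let $e=\sum_{I'}E_{I'}(y_0)$. By the Schwarz inequality, $|u''|^2*\phi_l\lesssim Q^n\cdot Q^nQ^{-2n}e=e$ on $N$. There are $O(Q^{w(l)})$ popular children, so $|u'|^2*\phi_l\lesssim Q^{w(l)}e$. This gives the second bound.

For the third we may assume that $\gamma(l)=W$ at $y_0$. The spectrum of $u'(\cdot,\tau)$ lies within $O(Q^{-l-1})$ of a translate of $W(l)$. So $|u'|^2$ is dominated by its average along $W(l)^\perp$, against a rapidly decaying weight of width $Q^{l+1}$. A plane $V$ close to $W$ is a complement of $W(l)^\perp$ at an angle bounded below. Hence the average of $|u'|^2*\phi_l$ over the disc is $\lesssim|u'|^2*\phi_{l+1}$, and this is $\lesssim e$ by \eqref{orth}.
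\end{proof}

\subsection*{Translation invariance}
The next lemma allows us to replace a function by its averages over discs. We enlarge the probability space by an independent vector $x_0$, uniformly distributed in a $Q$-adic cube much larger than all the scales below.

\begin{lm}\label{inv}
There are events $\Omega_{k,i}$, $0\leq i\leq k\leq L/2$, with the following properties. For fixed $M$, $\sum_{k,i}\Pb(\Omega_{k,i})=o(L^2)$ as $L\to\infty$, uniformly in $f$ and $Y$. If $0\leq l+i-2k\leq3$, $W$ is a colour and $G\geq0$ depends only on $(y,v_i)$, then
$$\E\big[G\,;\ k\in K,\ \gamma(i)=W,\ \Omega_{k,i}^c\big]\lesssim\|G\|_{l,k,W}.$$
\end{lm}

\begin{proof}
Put $d=n+7$. We choose $\eta$ small depending on $Q$, then $\zeta\leq\eta^2Q^{-d}$, then a large integer $D$, and finally $L$ large. Let
$$\mathcal C_{k,i}=\Big(x_0,\ v_i,\ \tau_k,\ \big\lfloor Q^{i-2k-D}\big(x+x_0-(\tau-Q^{2k}\tau_k)v_i\big)\big\rfloor\Big).$$
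For fixed $(k,i)$ use the coordinates
$$\dot\tau=Q^{-2k}\tau-\tau_k,\quad\dot v=Q^i(v-v_i),\quad X=Q^{i-2k}\big(x+x_0-(\tau-Q^{2k}\tau_k)v_i\big),$$
and put $Z=X-\dot\tau\dot v$. Each of the three variables
$$\mathcal C_{k-3D,i},\qquad\mathcal C_{k,i+3D},\qquad([k,k,k],x_0)$$
determines $v_i$ and $\tau_k$, and determines $X$ up to $O(1)$. The grid defining $\mathcal C_{k,i}$ has side $Q^D$ in these units and is randomly translated. So each of the three determines $\mathcal C_{k,i}$ outside an event of probability $O(Q^{-D})$. Moreover, the first determines $X$ and $\dot\tau$ up to $O(Q^{-2D})$, and the second determines $Z$ and $\dot v$ up to $O(Q^{-2D})$.

For a discrete variable $U$ and a $\sigma$-algebra $\mathcal A$, let $e(\mathcal A)\in[0,1]$ be the expected squared $\ell^2$ norm of the law of $U$ given $\mathcal A$. Under refinement it increases by the mean square change of this law. Adjoining a variable which $\mathcal A$ determines outside an event of probability $p$ increases it by $O(p)$.

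Apply this with $U=v_{i+d}$ along $\mathcal C_{k,i},\mathcal C_{k-3D,i},\dots$ for fixed $i$. Apply it also with $U=\tau_{k-d}$ along $\mathcal C_{k,i},\mathcal C_{k,i+3D},\dots$ for fixed $k$. The sums telescope. On average over $(k,i)$, adjoining the next term to $\mathcal C_{k,i}$ therefore changes the law of $U$ by $O(D/L+Q^{-D})$ in mean square.

Let $\sigma$ denote $Q$-adic intervals of length $Q^{-2d}$ for $\dot\tau$, and $\omega$ cubes of level $d$ for $\dot v$. The same letters denote their corners. Condition on an atom of $\mathcal C_{k,i}$, and let $\rho(\sigma)$ and $\pi(\omega)$ be the conditional probabilities. By the last paragraph, outside a set of atoms whose probability is as small as we like on average over $(k,i)$,
\begin{equation}\label{indep}
\begin{split}
\big|\E[g(X)1_\sigma1_\omega]-\pi(\omega)\E[g(X)1_\sigma]\big|&\leq\zeta,\\
\big|\E[g(Z)1_\sigma1_\omega]-\rho(\sigma)\E[g(Z)1_\omega]\big|&\leq\zeta
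\end{split}
\end{equation}
for all $\sigma,\omega$ and all $1$-Lipschitz $g$ with $|g|\leq1$. Put the excluded atoms into $\Omega_{k,i}$.

Call $\sigma$ or $\omega$ \emph{heavy} if its conditional probability is at least $\eta$. Add to $\Omega_{k,i}$ the event that some popular child of $I_i$ contains no heavy $\omega$, or some popular value of $\tau_{k-1}$ contains no heavy $\sigma$.

This event has small probability. A child with no heavy $\omega$ has conditional probability at most $Q^{nd}\eta$, and $\mathcal C_{k,i}$ is a function of $(y,v_i,x_0)$. So a given child is of this kind and also popular with probability at most $Q^{2n}Q^{nd}\eta$. For a given value of $\tau_{k-1}$ relative to $\tau_k$ we get in the same way $Q^3(Q^{2d}\eta+O(Q^{-D}))+O(Q^{-D})$, using $([k,k,k],x_0)$. This proves the first assertion.

Now fix an atom containing an outcome with $k\in K$ and $\gamma(i)=W$ outside $\Omega_{k,i}$. Write $\approx$ for equality up to $O(Q^{-d})$ in the bounded Lipschitz distance. Let $\mu_\sigma$ be the law of $X$ given $\sigma$, and $\nu_\omega$ the law of $Z$ given $\omega$. For heavy $\sigma$ and $\omega$, computing the law of $X$ given $(\sigma,\omega)$ from the two lines of \eqref{indep} yields
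$$\mu_\sigma\approx\nu_\omega+\sigma\omega.$$
Thus the $\mu_\sigma$ with $\sigma$ heavy are approximate translates of each other. Using this relation four times, each of them is approximately invariant under translation by $(\sigma'-\sigma'')(\omega'-\omega'')$ whenever all four are heavy. The other $\sigma$ have total probability at most $Q^{2d}\eta\leq Q^{-d}$. So the law of $X$ has the same invariance.

There are heavy $\sigma',\sigma''$ with $Q^{-2}\leq|\sigma'-\sigma''|\leq1$, and heavy $\omega_0,\dots,\omega_w$ in the selected children. The vectors $a_j=(\sigma'-\sigma'')(\omega_j-\omega_0)$ have length $O(1)$ and smallest singular value at least $Q^{-3}$. They span a plane $V$ close to $W$. Put $b=l+i-2k$, and let $\Gamma$ be the set of points of $\sum\Z a_j$ of norm at most $Q^{b+1}$. These points have coefficients $O(Q^7)$. So translation by any of them moves the law of $X$ by $O(Q^{7-d})=O(Q^{-n})$.

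Let $g_0(X)$ be the supremum of $G$ over the points with the given $\tau_k$ and $X$, and put $g(X)=\sup_{X'}g_0(X')(1-|X-X'|)^+$. Then $G\leq g(X)$. The supremum and Lipschitz constant of $g$ are $\lesssim Q^n\|G\|_{l,k,W}$. Since the lattice has a fundamental cell of diameter $O(1)$, the average of $g$ over any translate of $\Gamma$ is $\lesssim\|G\|_{l,k,W}$. Hence the conditional expectation of $G$ on the atom is $\lesssim\|G\|_{l,k,W}$.
\end{proof}

\subsection*{Counting information}
Fix $a\leq L$ and integers $0=i_0<i_1<\dots<i_J=a$. From now on the constants in $\preceq$ may depend on $J$. For $l\leq a$ put $k_j(l)=\lfloor(l+i_j)/2\rfloor$ and
$$B_j(l)=[l+1,k_j(l),i_j],\qquad B_j'(l)=[l,k_j(l),i_j].$$
For $l<a$ define
$$\Delta_j(l)=\imath(v_{i_{j+1}}|B_j(l))-\imath(v_{i_{j+1}}|B'_j(l)),\qquad F_l=n-\log G_l+\sum_{j<J}\Delta_j(l).$$
By \eqref{mono}, $\Delta_j(l)\succeq0$.

\begin{lm}\label{upper}
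We have $\ell\preceq_L2|K|$ and $\ell+\sum_{l<a}F_l\preceq_Lna/2+3\log\Lambda$.
\end{lm}

\begin{proof}
Put $\Theta_l=H(l,l,l)-\imath(v_l|y)$, $\Sigma_a=\Theta_a+\sum_{l<a}(n-\log G_l)$ and $\beta_k=\imath(\tau_{k-1}|[k,k,k])$.

By \eqref{const} and Plancherel's theorem, the sum of $\sup E_{I_L}$ over the atoms of $[L,L,L]$ is $\lesssim Q^{-nL}\|f\|_2^2$. Hence $\log E_{I_L}(y)\preceq\log\|f\|_2^2-nL-H(L,L,L)$. With \eqref{flow} this gives
$$\ell\preceq\log|Y|-\Sigma_L.$$
By Lemma \ref{energy} with $W=\Rn$, the sum of $\sup G_l$ over the atoms of $[l,l,l]$ inside an atom of $[l+1,l,l]$ is $\lesssim Q^n$. Therefore
$$n-\log G_l\succeq H(l,l,l)-H(l+1,l,l).$$
Also, by \eqref{mono},
$$H(l+1,l+1,l+1)+\beta_{l+1}=H(l+1,l,l+1)\succeq H(l+1,l,l)+\imath(v_{l+1}|v_l,y).$$
Adding these, $\Sigma_{l+1}\succeq\Sigma_l-\beta_{l+1}$. So
\begin{equation}\label{step}
\ell\preceq_L\log|Y|-\Sigma_a+\sum_{k>a}\beta_k.
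\end{equation}

On an atom of $[k,k,k]$ the variable $\tau_{k-1}$ takes at most $Q^2$ values, and at most two of them are popular if $k\notin K$. Thus $\beta_k\preceq2\cdot1_K(k)$. Since $\Sigma_0\geq\log|Y|-C/M$, the first assertion is \eqref{step} with $a=0$.

For the second, note that $B_j(l)$ refines $B'_j(l+1)$. By \eqref{mono} and telescoping,
$$\sum_{l<a}\Delta_j(l)\preceq_L\imath(v_{i_{j+1}}|B'_j(a))-\imath(v_{i_{j+1}}|v_{i_j},y).$$
Writing $k_j=k_j(a)$, we also have
$$H(a,k_{j+1},i_{j+1})+\imath(\tau_{k_j}|\tau_{k_{j+1}})\succeq H(a,k_j,i_{j+1})\succeq H(a,k_j,i_j)+\imath(v_{i_{j+1}}|B'_j(a)).$$
Sum over $j$ and use $k_J=a$ to get
$$\Sigma_a\succeq_LH(a,k_0,0)+\sum_{l<a}F_l-\imath(\tau_{k_0}|\tau_a).$$
An atom of $[a,k_0,0]$ lies over a spatial cube of side $Q^a$. By \eqref{KT} it contains $O(\Lambda^2Q^{na/2})$ points of $Y$, so $H(a,k_0,0)\succeq\log|Y|-na/2-2\log\Lambda$. Finally $\beta_k\preceq\imath(\tau_{k-1}|\tau_k)$, whence
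$$\imath(\tau_{k_0}|\tau_a)+\sum_{k>a}\beta_k\preceq_L\imath(\tau_{k_0})\preceq\log\Lambda.$$
Insert these bounds into \eqref{step}.
\end{proof}

We say that $i$ \emph{represents $l$ through $k$} if $k\in K$, $i\leq k$ and $0\leq l+i-2k\leq3$. This implies $i\leq l$.

\begin{lm}\label{lower}
Let $l<a$. Then $F_l\succeq n-w(l)$. On the event that $i_j$ represents $l$ through $k$ and $\Omega_{k,i_j}$ does not occur, $F_l\succeq w(i_j)$. If in addition $\gamma(i_j)=\gamma(l)$, then $F_l\succeq n$.
\end{lm}

\begin{proof}
The first claim follows from Lemma \ref{energy}. For the others, fix a colour $W$, and let $G$ be $G_l$ or $G_l1_{\{\gamma(l)=W\}}$. By Lemma \ref{energy} it suffices to prove that
\begin{equation}\label{transport}
\log G\preceq\log\Gamma+\sum_{j'<J}\Delta_{j'}(l)\quad\text{whenever }\Gamma\geq\|G\|_{l,l,W},
\end{equation}
on the part of the event where $\gamma(i_j)=W$.

Let $j_*$ be the last index with $i_{j_*}\leq l$, and put $G^{(j_*+1)}=G$. For $p=j_*,\dots,0$ define
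$$G^{(p)}(y,v)=\sum_\xi\Pb\big(v_{i_{p+1}}=\xi\,\big|\,B_p(l)\big)\sup_{y'\in B_p'(l)}G^{(p+1)}(y',\xi).$$
Here $B_p(l)$ and $B'_p(l)$ denote the atoms containing $(y,v)$, and $G^{(p)}=0$ if the first is null. Then $G^{(p)}$ depends on $v$ only through $v_{i_p}$.

The union of the boxes attached to one disc meets $O(1)$ atoms of $B_p(l)$, and on each of them the coefficients add up to $1$. Hence
$$\|G^{(p)}\|_{l,k_p(l),W}\lesssim\|G^{(p+1)}\|_{l,k_p(l),W}.$$
Since $k_p(l)$ increases with $p$ and $k_{j_*}(l)\leq l$, all these norms are $\lesssim\Gamma$.

Conditioning on $B_p'(l)$ gives $\E[Q^{-\Delta_p(l)}G^{(p+1)}/G^{(p)}]\leq1$, with $0/0=0$. Thus $\log G^{(p+1)}\preceq\log G^{(p)}+\Delta_p(l)$. On our event $j\leq j_*$ and $k\leq k_j(l)$, so Lemma \ref{inv} gives $\log G^{(j)}\preceq\log\Gamma$ there. Adding these relations and using $\Delta_{j'}\succeq0$ proves \eqref{transport}.
\end{proof}

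\subsection*{Sums of scales}
Given $\delta>0$, define $b_l$ as follows. If at least $\delta L$ indices of colour $\gamma(l)$ represent $l$, put $b_l=n$. Otherwise let $b_l$ be the largest among $n-w(l)$ and the integers $r$ such that at least $\delta L$ indices $i$ with $w(i)\geq r$ represent $l$. The next lemma is deterministic.

\begin{lm}\label{comb}
For every $\e>0$ there is $\delta>0$ such that the following holds for large $L$. If $D\geq0$ and $\sum_{l<a}b_l\leq na/2+D$ for all $a\leq L$, then $|K|\leq8D/n+C(n)\e L$.
\end{lm}

\begin{proof}
Put $d(l)=n-b_l\leq w(l)$. Consider the solutions of $i+l=2k+e$ with $k\in K$ and $e\in\{0,1,2,3\}$, subject to one of the conditions
\begin{itemize}
\item[(a)] $d(i)\geq r$ and $d(l)>n-r$, for a given $r\in\{1,\dots,n\}$;
\item[(b)] $d(i),d(l)>0$ and $\gamma(i)=\gamma(l)=W$, for a given colour $W$.
\end{itemize}
If $i\leq k$, then $i$ represents $l$, and by the definition of $b_l$ there are fewer than $\delta L$ such $i$ for each $l$. The case $l\leq k$ is symmetric. There are $O(L)$ solutions with $i,l>k$. So each system has $O(\delta L^2)$ solutions.

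By the removal lemma, for small $\delta$ we can destroy all of them by deleting at most $\e L$ elements of $K$ and setting $d=0$ at no more than $\e L$ indices. Delete also the $k>L/2-2$. Extend $d$ to a step function on $[0,L)$, and put $\mathbf K=\bigcup_k[k+1,k+2)\subset[0,L/2]$, the union being over the remaining $k$. Then (b) with $i=l=k+1$, and (a), give
\begin{equation}\label{rules}
d=0\text{ on }\mathbf K,\qquad d(x)+d(x')\leq n\ \text{ if }(x+x')/2\in\mathbf K.
\end{equation}
Also $\int_0^ad\geq na/2-D'$ for all $a\leq L$, where $D'=D+C\e L$.

We claim that if $\alpha\geq0$ and $\int_c^{c+x}d\geq n(1/2-\alpha)x$ for all $0\leq x\leq2b$, then
\begin{equation}\label{claim}
|\mathbf K\cap[c,c+b]|\leq8\alpha b.
\end{equation}
We may assume $c=0$, $\alpha\leq1/4$ and $\lambda=|\mathbf K\cap[0,b]|/b>0$. Let $a\in(0,b]$ maximize $|\mathbf K\cap[0,a]|-\lambda a$. Then $|\mathbf K\cap[a-x,a]|\geq\lambda x$ for $0\leq x\leq a$. We have $\lambda<1$, since $d$ does not vanish on $[0,a]$.

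For $1\leq r\leq n$ let $A_r=\{x\in[0,a]:d(x)\geq r\}$ and $\psi(y)=(1-\lambda)y-|A_r\cap[0,y]|$. As $A_r$ avoids $\mathbf K$, the maximum of $\psi$ on $[0,a]$ is attained at $a$. On the set where $\psi$ equals its running maximum, $\psi'=1-\lambda$ almost everywhere. So this set has length $\psi(a)/(1-\lambda)$, and its complement has length $|A_r|/(1-\lambda)$.

For $y$ in the complement there is $y_0<y$ with $|A_r\cap[y_0,y]|>(1-\lambda)(y-y_0)$. The $x\in[y_0,y]$ with $a-(y-x)/2\in\mathbf K$ fill a length at least $\lambda(y-y_0)$, so one of them lies in $A_r$. By \eqref{rules}, $d(2a-y)\leq n-r$. Summing over $r$,
$$\int_a^{2a}(n-d)\geq(1+\lambda)\int_0^ad.$$
Hence $na-2\alpha na\leq\int_0^{2a}d\leq na-\lambda na/4$, which is \eqref{claim}.

Let $c_j$ be the vertices of the greatest convex minorant of $a\mapsto\int_0^ad-na/2$ on $[0,L]$, and let $-n\alpha_j$ be its slope on $[c_j,c_{j+1}]$. For $c_j<L/2$ the claim applies with $c=c_j$, $\alpha=\alpha_j^+$ and $b=\min\{c_{j+1},L/2\}-c_j$. Therefore
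$$|\mathbf K|\leq8\sum_j\alpha_j^+(c_{j+1}-c_j)\leq8D'/n.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{schr}]
Given $\e$, take $\delta$ from Lemma \ref{comb} and $J_0$ with $(1-\delta)^{J_0}\leq\e^2$. Draw $J_0$ indices uniformly from $\{0,\dots,L-1\}$, independently of each other and of everything else. Let $a$ run through an $\e L$-net of $O(1/\e)$ integers in $[1,L]$. For each such $a$, let the $i_j$ be $0$, $a$ and the drawn indices below $a$.

If $b_l>n-w(l)$, then at least $\delta L$ indices witness the value of $b_l$. The probability that none of them is drawn is at most $\e^2$. The expected number of $l$ which some drawn $i$ represents through a $k$ for which $\Omega_{k,i}$ occurs is at most $4J_0L^{-1}\sum\Pb(\Omega_{k,i})=o(L)$. Thus Lemma \ref{lower} gives
$$\E\sum_{l<a}(b_l-F_l)^+\leq C(n,J_0)L/M+n\e^2L+o(L).$$
Choose $M$ large and then $L$ large, and sum over the net. By Lemma \ref{upper} there is an outcome for which
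$$\ell\leq2|K|+C(n)\e L,\qquad\ell+\sum_{l<a}b_l\leq na/2+3\log\Lambda+C(n)\e L$$
for all $a$ in the net, and hence for all $a\leq L$. If $\ell\geq0$, Lemma \ref{comb} gives $|K|\leq(24/n)\log\Lambda+C(n)\e L$. This proves \eqref{goal}.
\end{proof}

\section{Mattila's integral}\label{integral}

We first split a set into a part of small additive energy and a bounded number of parts which have good Fourier majorants. Additive energy was used for a related purpose by Dyatlov and Zahl \cite{DyZ}. It is essential that $D$ below does not depend on $n$.

\begin{lm}\label{cover}
For every $\eta>0$ there is an integer $D=D(\eta)$ with the following property. Let $\Lambda\geq2$, $m>0$ and $B\subset\Z^n$ with $|B|\leq\Lambda^3m$. Then $B$ is a disjoint union of sets $B_0,\dots,B_D$, where $\mathcal E(B_0)\leq\Lambda^{-7}m^3$, and for each $j\geq1$ there is a finitely supported $h:\Z^n\to[0,\infty)$ such that
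\begin{itemize}
\item[(i)] $h\geq1$ on $B_j$ and $\|\widehat h\|_{L^1(\mathbb T^n)}\leq\Lambda^D$;
\item[(ii)] $|\spt h\cap B(x,r)|\leq\Lambda^D\sup_z|B\cap B(z,r)|$ for all $x$ and $r$;
\item[(iii)] $\sum_{h(z)>\Lambda^\eta}h(z)^2\leq\Lambda^{-5}m$.
\end{itemize}
\end{lm}

\begin{proof}
Apply the Balog--Szemer\'edi--Gowers theorem repeatedly, as long as the remaining set has energy greater than $\Lambda^{-7}m^3$. We get $B=B_0\cup Y_1\cup\dots\cup Y_J$, where, with an absolute constant $C_1$,
$$J\leq\Lambda^{C_1},\qquad|Y_j|\geq\Lambda^{-C_1}m,\qquad|Y_j+Y_j|\leq\Lambda^{C_1}|Y_j|.$$
Put $C_2=4C_1+5$.

A \emph{cluster of order $p$} is a union $P$ of some of the $Y_j$, together with one of them, $Y$, such that $P$ is covered by $\Lambda^p$ translates of $Y-Y$. Its \emph{hull} is $H=P-Y+Y$. By the Pl\"unnecke--Ruzsa and covering lemmas, each of $H$, $H+H$ and $H-H$ is covered by $\Lambda^{O_p(1)}$ translates of $Y-Y$.

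Call two clusters \emph{adjacent} if their hulls satisfy $|H\cap H'|>\Lambda^{-C_2}m$. Every cluster is adjacent to itself. If two clusters of order $p$ are adjacent, the covering lemma applied to $H'$ and $H\cap H'$ shows that $H'$ is covered by $\Lambda^{O_p(1)}$ translates of $H-H$, and hence of $Y-Y$.

Start with the clusters $Y_j$. At each stage, set aside all clusters adjacent to at most $\Lambda^\eta$ clusters. Among the others choose a maximal family whose sets of neighbours are pairwise disjoint. Every cluster not set aside is within two steps of a chosen one, and we merge it with one such. The merged clusters have order bounded in terms of the previous order. Their number has dropped by a factor $\Lambda^\eta$. So the process ends after at most $C_1/\eta+2$ stages, and all orders are bounded in terms of $\eta$.

Let $B_j$ be the union of the clusters set aside at stage $j$, and put
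$$h=\sum|Y|^{-1}1_{P-Y}*1_Y,$$
summing over those clusters. Each term equals $1$ on $P$ and is at most $1_H$. Its Fourier transform has $L^1$ norm at most $(|P-Y|/|Y|)^{1/2}$. This gives (i). Double counting gives
$$|H\cap B(x,r)|\,|Y|\leq|H+Y|\sup_z|Y\cap B(z,r)|,$$
which implies (ii). If $h(z)>\Lambda^\eta$, then $z$ lies in the hulls of two non-adjacent clusters. There are at most $J^2\Lambda^{-C_2}m$ such $z$, and $h\leq J$. This gives (iii).
\end{proof}

Fix a smooth radial function $0\leq\chi\leq1$, equal to $1$ for $1/2\leq|\xi|\leq3$ and supported where $1/4\leq|\xi|\leq4$. For finite measures put
$$A(\mu_1,\mu_2;\tau)=\int\widehat{\mu_1}(\xi)\overline{\widehat{\mu_2}(\xi)}\chi(\xi)e^{-\pi i\tau|\xi|^2}\,d\xi.$$

\begin{lm}\label{weak}
For every $0<\kappa<1$ there is $n_1$ such that the following holds for $n\geq n_1$, $0<t\leq n$, $\e>0$ and all sufficiently large $\rho$. Let $\mu_1,\mu_2$ be supported in cubes of side $\rho$, with $\mu_j(B(x,r))\leq r^t$ for all $x$ and $r$. Let $0<\lambda\leq1$ and
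$$m=\|\mu_1\|+\|\mu_2\|>0,\qquad\Lambda=\lambda^{-1}\rho^{\e+(2t-n)^+}.$$
If $T$ is a $1$-separated set of times with $\rho\leq|\tau|\leq2\rho$ and $|A(\mu_1,\mu_2;\tau)|\geq\lambda m$, then $|T|\leq\lambda^{-1}\Lambda^\kappa$.
\end{lm}

\begin{proof}
It is enough to prove this when $|T|\leq\Lambda^2$. Let $\eta=\kappa/4$ and $D=D(\eta)$. Define $f$ by $\widehat f=\chi\widehat{\mu_1}$, so that $A(\mu_1,\mu_2;\tau)=\langle S_\tau f,\mu_2\rangle$. We have $\|f\|_\infty\lesssim1$, $\|f\|_1\lesssim m$ and $m\leq\Lambda\rho^{n/2}$. By \eqref{disp}, $\|S_\tau f\|_\infty\lesssim\Lambda$. Errors of size $O(\Lambda^{-5/4}m)$ are negligible compared with $\lambda m$.

For $P\subset\Z^n$ let $\mu_P$ be the restriction of $\mu_2$ to $P+[0,1)^n$. Let $B$ be the set of $z$ with $\mu_2(z+[0,1)^n)\geq\Lambda^{-3}$. The rest of $\mu_2$, smoothed at unit scale, has squared $L^2$ norm $O(\Lambda^{-3}m)$, so its contribution is negligible. We have
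$$|B|\leq\Lambda^3m,\qquad|B\cap B(x,r)|\leq\Lambda^4\min\{r,\rho\}^{n/2}\quad\text{for }r\geq1.$$
Apply Lemma \ref{cover} to $B$.

Let $F$ be the convolution of $\mu_{B_0}$ with a Gaussian. Then $\langle S_\tau f,\mu_{B_0}\rangle=\langle f',S_{-\tau}F\rangle$, where $\|f'\|_{4/3}\lesssim m^{3/4}$. Also $\|F*F\|_2^2\lesssim\mathcal E(B_0)$. By H\"older's inequality and \eqref{disp},
$$|\langle S_\tau f,\mu_{B_0}\rangle|\lesssim m^{3/4}(\rho^{-n}\Lambda^{-7}m^3)^{1/4}\leq\Lambda^{-5/4}m.$$

Now fix $j\geq1$ and the corresponding function $h$. Take a Schwartz function $\varphi\geq0$ with $\varphi\geq1$ on $[0,1]^n$ and $\spt\widehat\varphi\subset B(0,1)$. Put $\Phi=\sum_zh(z)\varphi(\cdot-z)$. Then $\|\widehat\Phi\|_1\lesssim\Lambda^D$, and $\Phi\geq1$ on $\spt\mu_{B_j}$. The spectrum of $\Phi S_\tau f$ lies in $B(0,5)$. Let $g$ be obtained from the measure $\Phi^{-1}\mu_{B_j}$ by a smooth Fourier cutoff equal to $1$ on $B(0,5)$ and supported in $B(0,6)$. Then $g$ does not depend on $\tau$, $\|g\|_2^2\lesssim m$, and
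$$\langle S_\tau f,\mu_{B_j}\rangle=\langle\Phi S_\tau f,g\rangle=\langle q_\tau,S_{-\tau}g\rangle,\qquad q_\tau=S_{-\tau}(\Phi S_\tau f).$$

The point is that $q_\tau$ lives on a small set. Let $q^*_\tau(z)$ be the supremum of $|q_\tau|$ on $z+[0,1]^n$. By \eqref{gal},
$$\sum_{z\in\Z^n}q_\tau^*(z)\lesssim\Lambda^Dm,\qquad\sum_{z\in\Z^n\cap B(x,r)}q^*_\tau(z)\lesssim\Lambda^D\min\{r,\rho\}^t\quad\text{for }r\geq1.$$
So $Y_\tau=\{z\in\Z^n:q_\tau^*(z)\geq\Lambda^{-D-3}\}$ satisfies \eqref{KT} with $R=2\rho$ and constant $\Lambda^{2D+4}$. The same is true of $\spt h$, by (ii). Outside $Y_\tau+[0,1]^n$ the function $q_\tau$ has squared $L^2$ norm $O(\Lambda^{-3}m)$.

Next split $h$ at the level $\Lambda^\eta$. Using (iii) and $\|S_\tau f\|_\infty\lesssim\Lambda$ for the upper part,
$$\|q_\tau\|_2^2=\|\Phi S_\tau f\|_2^2\lesssim\Lambda^{2\eta}\sum_{z\in\spt h}|S_\tau f|^2*\phi(z)+\Lambda^{-3}m.$$
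Consequently, up to a negligible error,
$$|\langle S_\tau f,\mu_{B_j}\rangle|\lesssim\Lambda^\eta\Big(\sum_{z\in\spt h}|S_\tau f|^2*\phi(z)\Big)^{1/2}\Big(\sum_{z\in Y_\tau}|S_{-\tau}g|^2*\phi(z)\Big)^{1/2}.$$
Sum over $\tau\in T$ and $j$, use the Schwarz inequality, and apply Theorem \ref{schr} to both $f$ and $g$. We obtain
$$|T|\lambda m\lesssim\Lambda^\eta\rho^{\e\eta}\Lambda^{48(2D+4)/n}m.$$
If $n\geq n_1=48(2D+4)/\eta$, the right hand side is at most $\Lambda^{3\eta}m$. For large $\rho$ the remaining factor $\Lambda^\eta$ absorbs the constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\kappa'=\kappa/3$, and take $n_0(\kappa)$ to be the number $n_1$ of Lemma \ref{weak} for $\kappa'$. For later use we prove a little more than \eqref{maineq}: for $|h|\leq R^2/2$,
\begin{equation}\label{shift}
\int_R^{2R}\sigma(\mu)(r)\,\sigma(\nu)(\sqrt{r^2+h})\,r^{n-1}\,dr\lesssim R^{-(1-\kappa)(s+t-n)}\|\mu\|\|\nu\|.
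\end{equation}

Let $\mu_1,\mu_2$ be as in Lemma \ref{weak}. By the Schwarz inequality and \eqref{disp},
$$|A(\mu_1,\mu_2;\tau)|\lesssim\lambda_0m,\qquad\lambda_0=\min\{1,\rho^{t-n/2}\}.$$
Integrating the bound of the lemma over $\lambda\lesssim\lambda_0$ gives
$$\int_{\rho\leq|\tau|\leq2\rho}|A(\mu_1,\mu_2;\tau)|^2\,d\tau\lesssim m^2\rho^{\e+\kappa'(2t-n)^+}\lambda_0^{1-\kappa'}\leq m^2\rho^{\e+\kappa'(2t-n)}.$$
For $t<n/2$ the last step uses $1-\kappa'\geq2\kappa'$. For bounded $\rho$ the estimate is trivial.

Let $\tilde\nu$ be $R^t$ times the image of $\nu$ under $x\mapsto Rx$. Then $\tilde\nu(B(x,r))\leq r^t$ for all $r$. Put $A_\nu(\tau)=A(\tilde\nu,\tilde\nu;\tau)$, and define $\tilde\mu$ and $A_\mu$ in the same way with exponent $s$.

For $\rho\leq|\tau|\leq2\rho$ the kernel of the form $A$ is $O_N(|x-y|^{-N})$ when $|x-y|\geq C\rho$. Split $\tilde\nu$ into cubes of side $\rho$. Distant pairs of cubes contribute $O_N(\rho^{-N}\|\tilde\nu\|)$. For the nearby pairs the last estimate and Minkowski's inequality give
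$$\|A_\nu\|_{L^2(\rho\leq|\tau|\leq2\rho)}\lesssim R^t\|\nu\|\rho^{\e+\kappa'(t-n/2)},$$
and similarly for $A_\mu$. For $|\tau|\leq1$ we have $|A_\nu|\lesssim R^t\|\nu\|$. For $|\tau|\geq CR$ we have $|A_\nu|\lesssim_NR^t\|\nu\||\tau|^{-N}$, because $\chi$ vanishes near the origin. Take $\e=\kappa'(s+t-n)$ and sum over dyadic $\rho$. By the Schwarz inequality,
\begin{equation}\label{time}
\int_\R|A_\mu||A_\nu|\,d\tau\lesssim R^{s+t+\kappa(s+t-n)}\|\mu\|\|\nu\|.
\end{equation}

In polar coordinates, $A_\nu$ is the Fourier transform of the non-negative function $R^{2t}\sigma(\nu)(Rr)r^{n-2}\chi(r)$, regarded as a function of $r^2/2$. The same holds for $A_\mu$. By Plancherel's theorem, the left hand side of \eqref{shift} is therefore at most a constant times $R^{n-2s-2t}\int|A_\mu||A_\nu|$. Now \eqref{time} gives \eqref{shift}.
\end{proof}

\section{Distances and intersections}

\begin{proof}[Proof of Theorem \ref{dist}]
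By Frostman's lemma and scaling, there are $s+t>n$ and non-zero measures $\mu\in\F_s$ on $A$ and $\nu\in\F_t$ on $B$. Let $\omega$ be the image of $\mu\times\nu$ under $(x,y)\mapsto x-y$, averaged over all rotations. Then $\widehat\omega(\xi)$ is the mean of $\widehat\mu\,\overline{\widehat\nu}$ over the sphere of radius $|\xi|$. So
$$|\widehat\omega(\xi)|^2\lesssim\sigma(\mu)(|\xi|)\,\sigma(\nu)(|\xi|).$$
By Theorem \ref{main}, $\omega\in L^2(\Rn)$. Since $\omega$ is carried by $\{z:|z|\in D(A,B)\}$, the set $D(A,B)$ has positive measure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{inter}]
We may assume that $A$ and $B$ are compact. Then the set $E$ of those $g$ for which \eqref{concl} fails is a Borel set, as in the proof of \cite[Theorem 4.1]{M3}. Suppose that \eqref{exc} is false. Then $E$ carries a non-zero measure $\theta$ with $\theta(B(g,r))\leq r^\alpha$ for some
$$\alpha>n(n-1)/2-(1-\kappa)(s+t-n).$$
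By Theorem \ref{slicing} we get a contradiction once we verify \eqref{L2}.

Let $R\leq|\xi|\leq2R$ and $u\geq1$. The set $\{g:|g^{-1}\xi-\eta|\leq u\}$ is covered by $O(u^{n-1}R^{(n-1)(n-2)/2})$ balls of radius $1/R$. It is empty if $||\eta|-|\xi||>u$. Since $\nu$ is supported in the unit ball, $|\widehat\nu|^2$ is dominated by its convolution with $(1+|\cdot|)^{-N}$, for any $N$. Hence
$$\int|\widehat\nu(g^{-1}\xi)|^2\,d\theta g\lesssim_NR^{n(n-1)/2-\alpha}\int_0^\infty\sigma(\nu)(r')(1+|r'-|\xi||)^{-N}\,dr'.$$
Multiply by $|\widehat\mu(\xi)|^2$, integrate, and substitute $r'^2=|\xi|^2+h$. The range $|h|>R^2/2$ contributes $O_N(R^{-N}\|\mu\|\|\nu\|)$. On the rest we apply \eqref{shift}. Thus the part of \eqref{L2} with $R\leq|\xi|\leq2R$ is
$$\lesssim R^{n(n-1)/2-\alpha-(1-\kappa)(s+t-n)}\|\mu\|\|\nu\|.$$
The exponent is negative, so we can sum over dyadic $R\geq1$. The part $|\xi|\leq1$ is trivial.
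\end{proof}

\section{Large sets of exceptional rotations}

The sets below are of the lattice type used by Falconer \cite{F}. The exceptional rotations come from rational points on the sphere.

\begin{proof}[Proof of Theorem \ref{example}]
Let $m_j$ be a sufficiently rapidly increasing sequence of integers. Put
$$\vartheta=1-s/n,\qquad\delta_j=m_j^{-n/s},\qquad N_j=\delta_j^{-\vartheta}/j,$$
so that $m_jN_j\delta_j=1/j$. The set
$$C=\{x\in[0,1]:\operatorname{dist}(x,m_j^{-1}\Z)\leq\delta_j\text{ for all }j\}$$
has dimension $s/n$, and $A=C^n$ has dimension $s$, see \cite{F}. Let $B=C\times[0,1]^{n-1}$, so that $\dim B=t$.

Let $G$ be the set of $e\in S^{n-1}$ such that, for infinitely many $j$, there is a point $p/q\in S^{n-1}$ with $p\in\Z^n$, $1\leq q\leq N_j$ and $|e-p/q|\leq\delta_j$. Suppose that $e=g(e_1)\in G$. For such a $j$ and for $x\in A$, $y\in B$, we have
$$(x-g(y))\cdot e=x\cdot p/q-y_1+O(\delta_j)\in(m_jq)^{-1}\Z+O(\delta_j).$$
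So the projection of $A-g(B)$ in the direction $e$ has length $O(m_jN_j\delta_j)=O(1/j)$. Hence $\mathcal L^n(A-g(B))=0$.

It remains to estimate $\dim G$. By Dirichlet's theorem on spheres \cite{KM}, for every $N>1$ the balls $B(p/q,C(qN)^{-1/2})$ with $p/q\in S^{n-1}$ and $q\leq N$ cover $S^{n-1}$. Distinct rational points of the sphere satisfy
$$|p/q-p'/q'|^2=2(qq'-p\cdot p')/(qq')\geq2/(qq').$$
So there are $O(N'^{\,n-1})$ of them with denominator at most $N'$. It follows that for $N=N_j$ the balls with $q\leq j^{-4}N_j$ cover a set of measure $O(j^{-2})$. By the Borel--Cantelli lemma, almost every $e$ is, for all large $j$, within $Cj^2/N_j$ of some $p/q$ with $q\leq N_j$.

For any $\vartheta'<\vartheta$ this distance is less than $\delta_j^{\vartheta'}$ when $j$ is large. The mass transference principle \cite[Theorem 3]{BV} says that if the upper limit of a sequence of balls with radii $r_i^{\vartheta'}\to0$ has full measure in $S^{n-1}$, then the upper limit of the concentric balls with radii $r_i$ has dimension at least $(n-1)\vartheta'$. Hence $\dim G\geq(n-1)\vartheta$.

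The map $g\mapsto g(e_1)$ is a smooth bundle with fibre $O(n-1)$. So the exceptional set has dimension at least
$$\frac{(n-1)(n-2)}2+(n-1)\Big(1-\frac sn\Big)=\frac{n(n-1)}2-(s+t-n)+\frac{2s-n}n.\qedhere$$
\end{proof}

\section{Some comments}

The number $n_0(\kappa)$ is large and I have not computed it. It comes from the exponent $D(\eta)$ in Lemma \ref{cover}, which grows exponentially in $1/\eta$. Theorem \ref{schr} holds for all $n$, but the argument does not decide whether \eqref{MI} converges for all $s+t>n$ when, say, $n=3$ or $n=4$.

Theorems \ref{inter} and \ref{example} leave the exact dimension of the exceptional set open. By Theorem \ref{example} and the proof of Theorem \ref{inter}, $\kappa$ cannot be replaced by $0$ in Theorem \ref{main} for any $n$.

Lemma \ref{weak} is almost a weak $L^1$ estimate in time. For $t=n/2$, removing the factor $\Lambda^\kappa$ from it would give the decay $\sigma(\mu)(r)\lesssim r^{-n/2+\e}$, and with it the pinned version of Falconer's conjecture. The present method does not reach this endpoint.

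\end{document}
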